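# The Strauss conjecture for obstacles, nontrapping metrics and large potentials in high dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove small-data global existence for $\partial_t^2u+Pu=|u|^p$, for every $p$ between the Strauss exponent and the conformal exponent, in every dimension $n\ge4$. The result holds outside strictly convex or star-shaped obstacles, for nontrapping metrics of sufficiently fast decay, and for large short-range potentials. It holds outside every nontrapping obstacle if the nonlinearity grows moderately for large $u$. No symmetry is assumed, and the data may decay at the critical rate $|x|^{-2/(p-1)}$. Except in the star-shaped case, we also prove uniqueness and scattering in the energy norm. Global existence down to the Strauss exponent for obstacles and metrics was previously known only for $n\le4$.

## 1. Introduction

Let $\Omega=\mathbb R^n\setminus\mathcal K$ be connected, where $\mathcal K\subset\{|x|<1\}$ is a smooth compact obstacle, possibly empty. Let $P=-\Delta_g+V$ with Dirichlet conditions. We study real solutions of
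$$
\partial_t^2u+Pu=F(u),\qquad (u,\partial_tu)|_{t=0}=(u_0,u_1),\tag{1.1}
$$
where
$$
F(0)=0,\qquad |F(u)-F(v)|\le C(|u|+|v|)^{p-1}|u-v|.\tag{1.2}
$$
Let $p_S$ be the positive root of $(n-1)p^2-(n+1)p-2=0$. The Strauss conjecture asserts that small data give global solutions when $p>p_S$.

### Previous results

*Flat space.* After work of John, Glassey, Zhou and Lindblad–Sogge, the conjecture was proved in all dimensions by Georgiev, Lindblad and Sogge [GLS]; see also [Tat]. Noncompactly supported data were treated in [DGK]. Blow-up can occur if the data decay more slowly than $|x|^{-2/(p-1)}$ [Tak]. Nonradial self-similar solutions, which have exactly this decay, were constructed for $n\le5$ in [KNO].

*Obstacles and metrics.* For nontrapping obstacles the conjecture is known for $n=4$ [DMSZ], $n=3,4$ [HMSSZ] and $n=2$ [SSW]. For asymptotically flat metrics it is known for $n=3,4$ [SW, WY, LMSTW, MW]; see [AMW] for a recent account. These proofs rely on Sobolev embedding on spheres, which in high dimensions needs more derivatives than $|u|^p$ has. Blow-up outside obstacles is known in high dimensions for $p<p_S$ [ZH], and outside a ball for $p=p_S$ [SoW].

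*Potentials.* For $n=3$ see [ST, GHK]. For $n\ge4$, Karageorgis [K] proved global existence and scattering at the critical decay rate, for radial data and small radial potentials.

### The new result

Throughout, $n\ge4$ and
$$
p_S<p<\frac{n+3}{n-1},\qquad k=\frac2{p-1}.
$$
Write $r=|x|$, $\langle x\rangle=(1+r^2)^{1/2}$ and $\partial=(\partial_t,\nabla)$. We assume that $g$ and $V$ are smooth and that, for some $\rho>k+1$ and $\delta,c>0$,
$$
|\nabla^j(g_{il}-\delta_{il})|\le C_j\langle x\rangle^{-\rho-j},\qquad
|V|+\langle x\rangle|\nabla V|\le C\langle x\rangle^{-2-\delta},\qquad
\langle Pf,f\rangle\ge c\|\nabla f\|_2^2. \tag{1.3}
$$
No smallness is assumed. The last condition excludes negative eigenvalues and zero-energy states, and is automatic if $V\ge0$. For $(u_0,u_1)\in\dot H^1_0(\Omega)\times L^2(\Omega)$ put
$$
\|(u_0,u_1)\|_{\mathcal D}=\sup_{R\ge1}R^{k+1-\frac n2}\big\||\nabla u_0|+|u_1|+\langle x\rangle^{-1}|u_0|\big\|_{L^2(R\le\langle x\rangle\le2R)}.
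$$
This norm is $O(\varepsilon)$ if $|u_0|\le\varepsilon\langle x\rangle^{-k}$ and $|\nabla u_0|+|u_1|\le\varepsilon\langle x\rangle^{-k-1}$. A *finite-energy solution* is a distributional solution with $(u,u_t)\in L^\infty_{loc}([0,\infty);\dot H_0^1\times L^2)$.

**Theorem.** *Assume (1.2), (1.3) and one of the following.*

* **(a)** *$V=0$, $g$ is Euclidean outside a compact set, $(\Omega,g)$ is nontrapping, and $\partial\Omega$ is strictly geodesically concave. An example is the Euclidean exterior of a convex obstacle with positive curvature.*
* **(b)** *$V=0$, $\Omega=\mathbb R^n$, and $g$ is nontrapping.*
* **(c)** *$\Omega=\mathbb R^n$ and $g$ is Euclidean.*
* **(d)** *$V=0$, $g$ is Euclidean outside a compact set, $(\Omega,g)$ is nontrapping, and $F$ also satisfies $|F(u)-F(v)|\le C(|u|+|v|)^{2/(n-2)}|u-v|$.*
* **(e)** *$V=0$, $g$ is Euclidean, and $\mathcal K$ is star-shaped about the interior point $0$.*

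*There is $\varepsilon_0>0$ such that, if $\varepsilon=\|(u_0,u_1)\|_{\mathcal D}\le\varepsilon_0$, then (1.1) has a global finite-energy solution with*
$$\sup_t\|\partial u(t)\|_2+\|u\|_X\le C\varepsilon,$$
*where $X$ is the weighted $L^{p+1}$ space defined in Section 2.*

*In cases (a)–(d) the finite-energy solution is unique and continuous in the energy norm. Moreover, there are $\omega>0$ and a finite-energy solution $u_+$ of $(\partial_t^2+P)u_+=0$ such that*
$$\|\partial(u-u_+)(t)\|_2\le C\varepsilon(1+t)^{-\omega}.$$

Since $p-1>2/(n-2)$, the extra condition in (d) restricts $F$ only for large $|u|$. It holds, for instance, for $F(u)=|u|^p(1+u^2)^{(1-p)/2}$. By the blow-up results above, neither $p_S$ nor $k$ can be lowered.

We do not treat the pure power outside a general nontrapping obstacle, we do not claim that the condition on $\rho$ is optimal, and we do not construct wave operators.

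### The method

We do not prove the estimate of [GLS] for $P$, and we commute no Lorentz or rotation field with the nonlinear equation. Instead we couple the weighted norm $\|u\|_X$ to a time-weighted local energy $Z$ through two inequalities:
$$
\|u\|_X\lesssim\varepsilon+\|u\|_X^p+Z,\qquad Z\lesssim\varepsilon+\big(\|u\|_X+\|\partial u\|_{L^\infty L^2}\big)^{(p+1)/2}.
$$
The first uses only flat estimates and treats the geometry as a source. This loses derivatives, and $Z$ pays for the loss. The second comes from a multiplier identity for the *nonlinear* equation. There $F$ appears only through the potential energy $|u|^{p+1}$, which is exactly what $X$ controls.

The multiplier is the fractional Morawetz multiplier of Lindblad and Sterbenz [LS]. Using local energy to pass from flat to perturbed estimates goes back to Smith–Sogge, Burq and Metcalfe; see [HMSSZ]. Trading space regularity of a rough nonlinearity for time regularity is an idea used by Kato and Pecher for Schrödinger equations.

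## 2. Notation and known estimates

Set
$$
q=p+1,\qquad \nu=k-\tfrac{n-1}2,\qquad \mu=\tfrac{(n-1)(p-1)}2,\qquad \beta=\tfrac{2\nu}q,
$$
$$
\kappa=1-(n+1)\big(\tfrac12-\tfrac1q\big),\qquad \theta=1-n\big(\tfrac12-\tfrac1q\big).
$$
The assumption on $p$ is equivalent to $0<\nu<\mu-1$. We have $2<q<4$ and $\nu,\beta,\kappa,\theta\in(0,1)$, and
$$
\kappa=\tfrac{(p-1)\beta}2=\tfrac{2-\mu}q,\qquad \theta=\kappa+\tfrac12-\tfrac1q,\qquad \beta+\tfrac1q=k\theta=\nu+\tfrac12-\theta. \tag{2.1}
$$
Since $\nu<\mu-1$, we can fix $\alpha$ with
$$
\beta/2<\alpha<\min\big(\beta,(\mu-1)/q\big).\tag{2.2}
$$
We may assume $\delta\le1/2$, so that $\rho>2+\delta$. The letter $\eta$ denotes small positive constants.

For $t\ge0$ let
$$\tau_\pm=1+|t\pm r|,\qquad w=\tau_+^\alpha\tau_-^{\beta-\alpha},\qquad A_U=\{U\le\tau_-<2U\},\quad U=1,2,4,\dots$$
Define
$$
\|u\|_X=\sup_U\|wu\|_{L^q(A_U)},\qquad\|G\|_Y=\sup_U\|w^pG\|_{L^{q'}(A_U)}.
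$$
Then $\|F(u)\|_Y\lesssim\|u\|_X^p$. Summing geometric series and using $q\alpha>\nu$ gives
$$
\|u\|_{L^q(\tau_+\ge T)}\lesssim T^{-\alpha}\|u\|_X,\qquad
\|u\|_{L^q(\tau_-\ge T)}\lesssim T^{-\beta}\|u\|_X,\qquad
\iint\tau_+^\nu|u|^q\lesssim\|u\|_X^q.\tag{2.3}
$$

Functions on $\Omega$ are extended by zero. Put $|Du|=|\partial u|+\langle x\rangle^{-1}|u|$. We use Hardy's inequality $\|Du\|_2\lesssim\|\partial u\|_2$ and
$$
\|f\|_q\lesssim\|f\|_2^\theta\|\nabla f\|_2^{1-\theta}.\tag{2.4}
$$
Fix a smooth radial function $0\le\psi\le1$ that vanishes for $r\le1$ and equals $1$ for $r\ge2$. Put $\psi_R=\psi(\cdot/R)$.

Let $\Box=\partial_t^2-\Delta$ on $\mathbb R^{1+n}$, and let $\Box^{-1}G$ be the solution with zero data at $t=0$.

**The flat estimate** [GLS, Theorem 1.2]. Let $\Gamma=t^2-r^2$ and $q_*=2(n+1)/(n-1)$. If $G=0$ for $t-r\le1$ and $2\le m\le q_*$, then
$$
\|\Gamma^{\gamma_1}\Box^{-1}G\|_{L^m}\lesssim\|\Gamma^{\gamma_2}G\|_{L^{m'}}\quad\text{for }\ \gamma_1<n(\tfrac12-\tfrac1m)-\tfrac12,\ \ \gamma_2>\tfrac1m.\tag{2.5}
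$$
For $m=q_*$ it also holds with $\gamma_1=\gamma_2=0$, which is Strichartz's inequality.

**Estimates for $P$.** Let $B=\sqrt P$, so that $\|Bf\|_2\approx\|\nabla f\|_2$. Put $\sigma=(1+\beta)/2$ and
$$\|v\|_{LE}=\|\langle x\rangle^{-\sigma}Dv\|_{L^2_{t,x}}.$$
Since $n>2\sigma+2$, the weighted Hardy inequality shows that $Dv$ may be replaced by $\partial v$ here.

In cases (a)–(c) let $\Omega'=\Omega$. In case (d) let $\Omega'=\{r>R_1\}$ with $R_1$ large. In these four cases,
$$
\|v\|_{LE}\lesssim\|\partial v(0)\|_2+\|K\|_{L^2_{t,x}}\quad\text{if }(\partial_t^2+P)v=K\text{ and }K=0\text{ on }\Omega',\tag{LE}
$$
$$
\|e^{itB}f\|_{L^{q_*}(\mathbb R\times\Omega')}\lesssim\|B^{1/2}f\|_2.\tag{S}
$$
The sources are as follows.

* In case (b) these are [SW, Theorems 1.2 and 1.4].
* In cases (a) and (d), [HMSSZ, §2] bounds $v$ in $L^2_tH^s_{loc}$ and $v_t$ in $L^2_tH^{s-1}_{loc}$, for $s=\frac12,1$. The bound is in terms of $\dot H^s\times\dot H^{s-1}$ data and a compactly supported $L_t^2H^{s-1}$ source. The case $s=1$, with the flat local energy estimate applied to $\psi_Rv$, gives (LE). The case $s=\frac12$, with [HMSSZ, Proposition 2.1] applied to $\psi_Rv$, gives (S) on $\{r>2R\}$. In case (a), (S) holds on all of $\Omega$ by [SS] and [HMSSZ, Theorem 1.3].
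* In case (c), (1.3) implies Assumption (L) of [D]. That paper proves (S) and a uniform resolvent bound. By Plancherel's theorem, the latter gives $\|v\|_{LE}\lesssim\|\langle x\rangle^{1/2+\eta}(\partial_t^2+P)v\|_{L^2}$ for zero data. For general data, subtract the flat solution $v^0$ and apply this to the source $-Vv^0$.

In cases (a)–(d), the proof uses nothing about $P$ except (1.3), (LE) and (S).

## 3. Two flat estimates

**Lemma 1.** $\|\Box^{-1}G\|_X\lesssim\|G\|_Y$.

*Proof.* For $m=q$, (2.5) holds with $(\gamma_1,\gamma_2)=(\frac{\mu-1}q-\eta,\frac1q+\eta)$. Interpolating the case $m=2$ with Strichartz's inequality gives the same estimate with $(-\frac\kappa2-\eta,\frac\kappa2+\eta)$. In both pairs $\gamma_2-\gamma_1=\kappa+2\eta$. By (2.2), a second interpolation gives the pair $(\alpha,\alpha+\kappa+2\eta)$. Since $(p-1)\alpha>\kappa$ and $\Gamma\ge1$ on the support of the source, we obtain the pair $(\alpha,p\alpha)$.

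Apply this to $G_U=1_{A_U}G$ in the variables $(t',x')=(t/U+3,x/U)$, and write $\Gamma'=t'^2-|x'|^2$. Both $G_U$ and $\Box^{-1}G_U$ are supported in $t'-|x'|\ge1$, and scaling gives
$$
\|\Gamma'^{\alpha}\Box^{-1}G_U\|_{L^q}\lesssim U^{2\kappa}\|\Gamma'^{p\alpha}G_U\|_{L^{q'}}.
$$
On $A_U$ we have $\Gamma'\lesssim\tau_+/U$. On the support of the solution we have $\Gamma'\gtrsim(1+\tau_-/U)\tau_+/U$. Since $\beta+2\kappa=p\beta$, it follows that
$$
\|w\Box^{-1}G_U\|_{L^q(A_{U'})}\lesssim(U'/U)^{\beta-\alpha}(1+U'/U)^{-\alpha}\|G\|_Y.
$$
This is summable in $U$, uniformly in $U'$, because $0<\beta-\alpha<\alpha$. ∎

For a function $f(x)$, a function $h(t)$ on $t\ge0$, and $R\ge1$, put
$$
|f|_\theta=\|f\|_{\dot H^{-1}}^\theta\|f\|_2^{1-\theta},\qquad
\|h\|_{m,R}=\sup_{T\ge R}T^\beta\|h\|_{L^m(T\le t+R\le2T)}.
$$
Multiplying $R$ by a constant gives an equivalent norm. If $f$ is supported in $r\le R$, then $|f|_\theta\lesssim R^\theta\|f\|_2\lesssim R\|f\|_q$.

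**Lemma 2.** *Let $R\ge1$.*

(i) *If $\Box v=0$ and the data of $v$ are supported in $r\le R$, then*
$$\|wv\|_{L^q(A_U)}\lesssim\min(U/R,R/U)^\eta R^{\nu+1/2}\|\partial v(0)\|_2.$$

(ii) *If $G$ is supported in $r\le R$ and $m\in\{2,q\}$, then*
$$\|\Box^{-1}G\|_X\lesssim R^{1+\frac1q-\frac1m}\big\||G(t)|_\theta\big\|_{m,R}.$$

*Proof.* First let $R=1$, and let $v$ be a free wave with data $(v_0,v_1)$ supported in the unit ball. Put
$$M_0=\|v_0\|_2+\|v_1\|_{\dot H^{-1}},\qquad M_1=\|\partial v(0)\|_2,\qquad M=M_0^\theta M_1^{1-\theta}.$$
Then $M_0\lesssim M\lesssim M_1$, and $v=0$ for $r>t+1$. Inside the light cone the fundamental solution is a multiple, possibly zero, of $\Gamma^{-(n-1)/2}$. Hence
$$
|v|\lesssim M_0(\tau_+\tau_-)^{-(n-1)/2}\qquad\text{for }t-r\ge3.\tag{3.1}
$$

Conservation of the $L^2\times\dot H^{-1}$ norm gives $\|v(t)\|_2\lesssim M_0$ and $\|(x_i\partial_j-x_j\partial_i)v(t)\|_2\lesssim M_1$. So $\psi r^{(n-1)/2}v(t)$ has norm $O(M_1)$ in $H^1(\mathbb R\times S^{n-1})$. For $t\ge6$, use Sobolev's inequality on this cylinder where $r\ge t/2$, and (3.1) where $r\le t/2$. For $t\le6$, use the ordinary Sobolev inequality. We get
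$$\|v(t)\|_{2n/(n-2)}\lesssim(1+t)^{-(n-1)/n}M_1,$$
and then $\|v(t)\|_q\lesssim(1+t)^{-\mu/q}M$ by Hölder's inequality.

Let $\Sigma_l=\{t\ge0,\ l\le t-r<l+1\}$ for real $l\ge-2$. Use the last bound if $l\le3$, and (3.1) otherwise. This gives
$$
\|wv\|_{L^q(\Sigma_l)}\lesssim(3+l)^{\beta-\alpha-\frac{n-1}2}M\Big(\int_0^\infty(1+t)^{q\alpha-\mu}dt\Big)^{1/q}\lesssim(3+l)^{-1-\eta}M,\tag{3.2}
$$
because $q\alpha<\mu-1$, $\beta-\alpha<\frac12$ and $n\ge4$. This proves (i) for $R=1$.

For (ii), note that $w(t,x)\le(1+s)^\beta w(t-s,x)$ for $0\le s\le t$. Duhamel's formula and (3.2) give, for integers $i$,
$$
\|w\Box^{-1}G\|_{L^q(\Sigma_i)}\lesssim\sum_{0\le j\le i+1}(2+i-j)^{-1-\eta}b_j,\qquad b_j=(1+j)^\beta\int_j^{j+1}|G(s)|_\theta\,ds.
$$
On each dyadic block of indices, the $\ell^q$ norm of $(b_j)$ is $O(b_*)$, where $b_*=\||G|_\theta\|_{m,1}$. Take the $\ell^q$ norm over $2+i\approx U$. For a small fixed $c>0$, the terms with $j\ge cU$ contribute $O(b_*)$ by Young's inequality. The other terms contribute $O(U^{1/q}U^{-1-\eta}U^{1/q'}b_*)$. This proves (ii) for $R=1$.

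For general $R$, rescale and use $w(t,x)\le R^\beta w(t/R,x/R)$. In (i) the resulting power of $R$ is $\beta+\frac{n+1}q+1-\frac n2=\nu+\frac12$. When $U\le R$, the weight inequality on $A_U$ has an additional factor $C(U/R)^{\beta-\alpha}$. In (ii), the factor $R^\beta$ is part of $\|\cdot\|_{m,R}$, and the remaining power is $\frac{n+1}q+2-\frac n2-\theta-\frac1m=1+\frac1q-\frac1m$. ∎

## 4. Local energy controls the weighted norm

In Sections 4–6 we assume in addition that $F$ is globally Lipschitz and that the data have bounded support. No constant will depend on the Lipschitz constant or on the support. Then (1.1) has a global solution $u\in C(H_0^1)\cap C^1(L^2)$, with finite propagation speed and conserved energy.

Fix $T_*<\infty$. **All norms of $u$ are taken over $0\le t\le T_*$.** Put
$$
N=\varepsilon+\|u\|_X+\|\partial u\|_{L^\infty L^2},\qquad N_1=\varepsilon+N^{q/2},
$$
$$
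e_R(t)=\|Du(t)\|_{L^2(r\le4R)},\qquad Z=\sup_{R\ge1}\ \max_{m\in\{2,q\}}R^{-\beta-1/m}\|e_R\|_{m,R}.
$$
These quantities are finite. Our goal is to show that $N\lesssim N_1$ whenever $N$ is small.

**Proposition 3.** $\|u\|_X\lesssim\varepsilon+\|u\|_X^p+Z$.

*Proof.* Let $R$ run over the dyadic numbers $R\ge R_0$, with $R_0$ large. Put $\chi_R=\psi_R-\psi_{2R}$ and $\Lambda_R=R^{\rho-1}$. Let $S_R$ be convolution in $x$ with a standard mollifier supported in $r\le\Lambda_R^{-1}$. Define
$$u^\flat=\sum_RS_R(\chi_Ru).$$
By (2.1) and $\rho>k+1$,
$$
\sum_R\Lambda_R^{-\theta}R^{\beta+1/q}=\sum_RR^{-(\rho-1-k)\theta}<\infty.\tag{4.1}
$$

If $z$ is supported in $r\le5R$, then $\|z\|_X\lesssim\|\,\|z(t)\|_q\|_{q,R}$. By (2.4), $\|(1-S_R)(\chi_Ru)(t)\|_q\lesssim\Lambda_R^{-\theta}e_R(t)$. Since
$$u-u^\flat=(1-\psi_{R_0})u+\sum_R(1-S_R)(\chi_Ru),$$
(4.1) gives $\|u-u^\flat\|_X\le C(R_0)Z$.

On $\mathbb R^{1+n}$, a summation by parts in the commutator terms gives
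$$
\begin{aligned}
\Box u^\flat={}&\sum_RS_R\chi_RF(u)+\sum_RS_R\chi_R(\Delta_g-\Delta)u-\sum_RS_R\chi_RVu\\
&-S_{R_0}[\Delta,\psi_{R_0}]u-\sum_{R>R_0}(S_R-S_{R/2})[\Delta,\psi_R]u.
\end{aligned}
$$
We estimate the contribution of the data and of each source to $\|u^\flat\|_X$.

*Data.* The $R$-th piece has energy norm $O(\varepsilon R^{-\nu-1/2})$. By Lemma 2(i), the total contribution is $O(\varepsilon)$.

*Nonlinearity.* The supports of the summands have bounded overlap, and unit translations change $\tau_\pm$ by bounded factors. So Lemma 1 gives $O(\|u\|_X^p)$.

*Commutators and metric.* We have $\|[\Delta,\psi_R]u\|_2\lesssim R^{-1}e_R$. The operator $S_R-S_{R/2}$ is bounded on $L^2$ and maps $L^2$ to $\dot H^{-1}$ with norm $O(\Lambda_R^{-1})$. Also
$$
\chi_R(\Delta_g-\Delta)u=\partial_i\big(\chi_R(g^{ij}-\delta^{ij})\partial_ju\big)+O\big(R^{-\rho-1}1_{r\le4R}|\nabla u|\big).
$$
This has $\dot H^{-1}$ norm $O(R^{-\rho}e_R)$, and $S_R$ maps $\dot H^{-1}$ to $L^2$ with norm $O(\Lambda_R)$. Since $R^{-\rho}=R^{-1}\Lambda_R^{-1}$, each summand $G_R$ of either kind satisfies
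$$|G_R(t)|_\theta\lesssim\Lambda_R^{-\theta}R^{-1}e_R(t).$$
Lemma 2(ii) with $m=2$ gives $\|\Box^{-1}G_R\|_X\lesssim\Lambda_R^{-\theta}R^{\beta+1/q}Z$. By (4.1), the total is at most $C(R_0)Z$. The same lemma bounds the contribution of $S_{R_0}[\Delta,\psi_{R_0}]u$ by $C(R_0)Z$.

*Potential.* Split $S_R\chi_RVu$ at $t=8R$. By Hölder's inequality, the part with $t\le8R$ has $Y$ norm at most
$$CR^{(p-1)\beta-2-\delta+(n+1)(p-1)/q}\|u\|_X=CR^{-\delta}\|u\|_X,$$
and Lemma 1 applies. For $t\ge8R$ we have $\tau_-\approx t$ on the support of $\chi_R$, and $|S_R\chi_RVu|_\theta\lesssim R^{-1-\delta}\|\chi_Ru\|_q$. So (2.3) and Lemma 2(ii) with $m=q$ again give $CR^{-\delta}\|u\|_X$. The total is $CR_0^{-\delta}\|u\|_X$, which is absorbed when $R_0$ is large. ∎

## 5. Local energy decay for the nonlinear equation

From now on $N$ is small. Let $\Phi(u)=\int_0^uF$, so that $|\Phi(u)|\lesssim|u|^q$.

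By (2.4), $\|v(t)-v(s)\|_q\lesssim\|\partial v\|_{L^\infty L^2}$ for $|t-s|\le1$. Averaging in $s$, on any time interval of length at least $1$ we get
$$
\|v\|_{L^\infty L^q}\lesssim\|\partial v\|_{L^\infty L^2}+\|v\|_{L^q_{t,x}}.\tag{5.1}
$$
A dyadic decomposition and (2.4) give $\|u_0\|_q\lesssim\varepsilon\sum_RR^{\theta-\nu-1/2}\lesssim\varepsilon$. These bounds and conservation of energy give
$$
\|u\|_{L^\infty L^q}\lesssim N,\qquad\|\partial u\|_{L^\infty L^2}\lesssim N_1.\tag{5.2}
$$

### 5.1. A multiplier identity

Let $Mv=av_t+Wv+\ell v$, where $a,\ell$ are functions of $(t,x)$ and $W$ is a time-dependent spatial vector field. Let $\mathbf n$ be the outer normal of $\Omega$. With gradients, inner products and integrals taken with respect to $g$, integration by parts gives, for $v$ vanishing on $\partial\Omega$,
$$
\int(v_{tt}-\Delta_gv)Mv=\frac{d\mathcal E}{dt}+\mathcal Q-\frac12\int_{\partial\Omega}(W\cdot\mathbf n)(\partial_{\mathbf n}v)^2.\tag{5.3}
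$$
Here
$$
\mathcal E=\int\tfrac a2(v_t^2+|\nabla v|^2)+v_tWv+\ell vv_t-\tfrac12\ell_tv^2,
$$
$$
\begin{aligned}
\mathcal Q=\int&-\tfrac{a_t}2(v_t^2+|\nabla v|^2)+v_t(\nabla a-W_t)\cdot\nabla v+(\tfrac12\operatorname{div}W-\ell)(v_t^2-|\nabla v|^2)\\
&+(\nabla_{\nabla v}W)\cdot\nabla v+\tfrac12(\ell_{tt}-\Delta_g\ell)v^2.
\end{aligned}
$$
We use (5.3) only when $W\cdot\mathbf n\le0$, and we drop the boundary term. The resulting inequality, integrated in time, extends to our solutions by approximating the data in $H_0^1\times L^2$ and the source in $L^1L^2$.

Suppose that $g$ is Euclidean, $a$ and $b$ are radial, $W=b\,\partial_r$ and $\ell=\frac{n-1}{2r}b$. Let $\nabla^\perp$ be the part of the gradient tangent to spheres, and let $c_n=(n-1)(n-3)/4>0$. Then the integrand of $\mathcal Q$ is
$$
\tfrac12(b_r-a_t)|\partial v|^2+(a_r-b_t)v_tv_r+\Big(\frac br-b_r\Big)\Big(|\nabla^\perp v|^2+c_n\frac{v^2}{r^2}\Big)+\frac{n-1}{4r}(b_{tt}-b_{rr})v^2.\tag{5.4}
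$$

### 5.2. Sources with half a time derivative

This subsection concerns cases (a)–(d). On a time interval $I$ define
$$
[H]_m=\sup_{0<h\le1}h^{-1/2}\|H(t+h)-H(t)\|_{L^m(\{t:\ t,t+h\in I\}\times\Omega')},\qquad\|H\|_*=\|H\|_{L^{q'}(I\times\Omega')}+[H]_{q'}.
$$
Let $\Pi_1=1_{[0,1]}(B)$, and let $\Pi_\lambda=1_{(\lambda/2,\lambda]}(B)$ for $\lambda=2,4,\dots$

**Lemma 4.** *Let $I=[t_0,t_1]$ with $1\le|I|\le2T$. Suppose that $(\partial_t^2+P)v=G+K+H$ on $I$, where $K$ vanishes on $\Omega'$ and $H$ vanishes outside $\Omega'$. Then*
$$
\|v\|_{LE}+T^{-\kappa/2}[v]_q\lesssim\|\partial v(t_0)\|_2+\|G\|_{L^1L^2}+\|K\|_{L^2L^2}+T^{\kappa/2}\|H\|_*.\tag{5.5}
$$
*For every interval $J\subset I$,*
$$
\Big\|\int_Je^{-isB}K\,ds\Big\|_2\lesssim\|K\|_{L^2L^2},\qquad\Big\|\Pi_\lambda\int_Je^{-isB}H\,ds\Big\|_2\lesssim\lambda^{-\kappa/2}T^{\kappa/2}\|H\|_*.\tag{5.6}
$$

*Proof.* We use the Christ–Kiselev lemma [CK]: an integral operator bounded from $L^a_t$ to $L^b_t$, with values in Banach spaces and $a<b$, remains bounded when its kernel is restricted to $s<t$.

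Hölder's inequality between (S) and conservation of the $L^2$ norm gives, on intervals of length $O(T)$,
$$
\|e^{\pm itB}\Pi_\lambda f\|_{L^q_tL^q(\Omega')}\lesssim T^{\kappa/2}\lambda^{(1-\kappa)/2}\|f\|_2.\tag{5.7}
$$

*Step 1: the case $H=0$.* Let $\mathcal N$ be the right side of (5.5). The bound on $\|v\|_{LE}$ follows from (LE) and Duhamel's formula. The first bound in (5.6) is dual to the homogeneous case of (LE). Combining it with (5.7) and the Christ–Kiselev lemma gives
$$\|\partial_t\Pi_\lambda v\|_{L^q(I\times\Omega')}\lesssim T^{\kappa/2}\lambda^{(1-\kappa)/2}\mathcal N.$$
For $\lambda\ge2$ the same bound holds for $\lambda\Pi_\lambda v$. Since $\sum_\lambda\min(h,\lambda^{-1})\lambda^{(1-\kappa)/2}\lesssim h^{1/2}$, we obtain (5.5).

*Step 2: extension of $H$ by zero.* Let $d(h)$ be the supremum of $\|H\|_{L^{q'}(J\times\Omega')}$ over intervals $J\subset I$ of length $h$. If $h\le1/3$, each such $J$ has an adjacent translate in $I$. Comparing the two gives
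$$d(h)\le h^{1/2}[H]_{q'}+2^{-1/q'}d(2h).$$
Since $1/q'>1/2$, iteration gives $d(h)\lesssim h^{1/2}\|H\|_*$. Hence, for any interval $J\subset I$, the norm $\|1_JH\|_*$ computed on $\mathbb R$ is $O(\|H\|_*)$. So we may extend $H$, or $1_JH$, by zero.

*Step 3: the source $H$.* Now take zero data and $G=K=0$. Put
$$\mathcal RH(t)=\int_{-\infty}^te^{\pm i(t-s)B}H(s)\,ds.$$
Then $v_t$ and $Bv$ are linear combinations of the two functions $\mathcal RH$. By (5.7), its dual, (LE) and the Christ–Kiselev lemma,
$$
\|\Pi_\lambda\mathcal RH\|_{L^q(I\times\Omega')}\lesssim T^\kappa\lambda^{1-\kappa}\|H\|_{L^{q'}},\tag{5.8}
$$
$$
\|\langle x\rangle^{-\sigma}(1,\nabla B^{-1})\Pi_\lambda\mathcal RH\|_{L^2(I\times\Omega)}\lesssim T^{\kappa/2}\lambda^{(1-\kappa)/2}\|H\|_{L^{q'}}.\tag{5.9}
$$
For $\lambda\ge2$, apply (5.8) to $H(\cdot+h)-H$. For $\lambda=1$, use it to bound $\partial_t\Pi_1v$. This gives $[\Pi_\lambda v]_q\lesssim T^\kappa\lambda^{-\kappa}\|H\|_*$, which is summable.

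For the $LE$ norm, (5.9) handles $\lambda=1$. For $\lambda\ge2$, write $H=H'+H''$ with $H'(t)=\lambda\int_0^{1/\lambda}H(t-h)\,dh$. Then
$$
\|H''\|_{L^{q'}}+\lambda^{-1}\|\partial_tH'\|_{L^{q'}}\lesssim\lambda^{-1/2}\|H\|_*,\qquad\mathcal RH'=\pm iB^{-1}(H'-\mathcal R\partial_tH').
$$
By (5.9), which also holds with the bounded multiplier $\lambda B^{-1}\Pi_\lambda$ in place of $\Pi_\lambda$, the terms containing $H''$ and $\partial_tH'$ contribute $O(T^{\kappa/2}\lambda^{-\kappa/2}\|H\|_*)$.

For the remaining term, (2.4) and duality give $\|\Pi_\lambda\|_{L^{q'}\to L^2}\lesssim\lambda^{1-\theta}$. With Young's inequality in time,
$$
\|B^{-1}\Pi_\lambda H'\|_{L^2L^2}\lesssim\lambda^{-\theta+\frac12-\frac1q}\|H\|_{L^{q'}}=\lambda^{-\kappa}\|H\|_{L^{q'}}.
$$
Summing in $\lambda$ proves (5.5). The second bound in (5.6) follows from the dual of (5.7), the same splitting of $1_JH$, and integration by parts over $\mathbb R$. ∎

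We apply the lemma with
$$v=\zeta u,\qquad H=1_{\Omega'}\zeta F(u),\qquad K=1_{\Omega\setminus\Omega'}\zeta F(u).$$
Here $0\le\zeta\le1$, $|\zeta_t|\lesssim1$, and $\zeta(t,\cdot)$ is supported in a set $O$. Let $L=\|u\|_{L^q(I\times O)}$. By (1.2), on $O$,
$$
|H(t+h)-H(t)|\lesssim(|u(t+h)|+|u(t)|)^{p-1}\big(|v(t+h)-v(t)|+h|u(t)|\big).
$$
In case (d) we have $|K|\lesssim1_{r\le R_1}|u|^{2/(n-2)}|v|$, and in cases (a)–(c) we have $K=0$. The Hölder and Sobolev inequalities therefore give
$$
\|H\|_*\lesssim L^{p-1}([v]_q+L),\qquad\|K\|_{L^2L^2}\lesssim N^{2/(n-2)}\|Dv\|_{L^2(I\times\{r\le R_1\})}.\tag{5.10}
$$
The quantity $[v]_q$ is finite a priori. Indeed, $F$ is globally Lipschitz, so (5.5) applies with the whole source placed in $G$.

### 5.3. The local estimate

Let $8\le T\le T_*$ and $I_T=[T/2,\min(2T,T_*)]$. Choose a smooth cutoff $\zeta_T=\zeta_1(t/T,x/T)$ that vanishes near $t=T/2$ and for $r\ge T/4$, and equals $1$ where $t\ge T$ and $r\le T/8$. Put
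$$
v_T=\zeta_Tu,\qquad y_T=T^{-1/2}\|Du\|_{L^2(I_T\times\{r\le T/4\})}.
$$

**Lemma 5.** *In all cases (a)–(e), on $I_T$,*
$$\|\partial v_T\|_{L^\infty L^2}+\|v_T\|_{LE}\lesssim y_T+N^{q/2}T^{-\beta}.$$

*Proof.* Write $v=v_T$ and $\zeta=\zeta_T$. Then $(\partial_t^2+P)v=\zeta F(u)+G$ with zero data, where $G=[\partial_t^2-\Delta_g,\zeta]u$ satisfies $\|G\|_{L^1L^2}\lesssim y_T$. By (2.3),
$$L=\|u\|_{L^q(I_T\times\{r\le T/4\})}\lesssim NT^{-\beta}.$$

Multiply the equation by $v_t$ and use
$$\zeta F(u)v_t=\partial_t(\zeta^2\Phi(u))+\zeta\zeta_t(uF(u)-2\Phi(u)).$$
By (5.1) and (5.2),
$$\int\zeta^2|u|^q\,dx\le\|u\|_q^{q-2}\|v\|_q^2\lesssim N^{q-2}(\|\partial v\|_{L^\infty L^2}+L)^2.$$
After absorption, $\|\partial v\|_{L^\infty L^2}^2\lesssim y_T^2+N^{q-2}L^2+L^q$. This proves the energy bound.

In cases (a)–(d), (5.5) and (5.10) give
$$
\|v\|_{LE}+T^{-\kappa/2}[v]_q\lesssim y_T+N^{2/(n-2)}\|v\|_{LE}+T^{\kappa/2}L^{p-1}([v]_q+L).
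$$
Since $L^{p-1}\lesssim N^{p-1}T^{-2\kappa}$, we can absorb the terms containing $v$. What remains is $O(y_T+N^pT^{-\beta})$, and $p\ge q/2$.

In case (e), use (5.3) and (5.4) with $a=0$ and $b=1-(1+r)^{1-2\sigma}$. Since $\mathcal K$ is star-shaped, $W\cdot\mathbf n\le0$. Since $b$ is concave and $b(0)=0$, the expression (5.4) is at least $\frac12b_r|\partial v|^2$. Also $|\mathcal E|\lesssim\|\partial v\|_2^2$ and $\|Mv\|_2\lesssim\|\partial v\|_2$. Finally,
$$
\int\zeta F(u)Mv=\int(\zeta W\zeta+\ell\zeta^2)uF(u)-\operatorname{div}(\zeta^2W)\Phi(u),
$$
and the time integral of this is $O(L^q)$. Therefore $\|v\|_{LE}^2\lesssim\|\partial v\|_{L^\infty L^2}^2+y_T^2+L^q$. ∎

## 6. The weighted norm controls local energy

**Proposition 6.** *If $N$ is small, then $Z\lesssim N_1$.*

*Proof.* Let $\gamma=1+\nu\in(1,2)$ and define
$$
\mathsf e=\tau_+^\gamma\Big((u_t+u_r)^2+|\nabla^\perp u|^2+\frac{u^2}{r^2}\Big)+\tau_-^\gamma|\partial u|^2,
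$$
$$
E(t)=\int\mathsf e\,dx,\qquad\mathcal M=\sup_{T\ge1}\frac1T\int_0^{\min(T,T_*)}E(t)\,dt<\infty.
$$
Since $\gamma<2\nu+1$, we have $E(0)\lesssim\varepsilon^2$. Since $\tau_+\lesssim\langle x\rangle\tau_-$ and $\gamma<2$,
$$
\tau_+^\gamma\langle x\rangle^{-2}(|\partial u|^2+u^2)\lesssim\mathsf e.\tag{6.1}
$$
We also have
$$y_T^2\lesssim T^{-\gamma}\mathcal M.\tag{6.2}$$
We first prove that $\mathcal M\lesssim N_1^2$.

*Step 1: the flat multiplier.* Let $f(s)=(1+s^2)^{\gamma/2}$ and
$$
a=\tfrac12\big(f(t+r)+f(t-r)\big),\qquad b=\tfrac12\big(f(t+r)-f(t-r)\big),\qquad\ell=\tfrac{n-1}{2r}b.
$$
Let $\mathcal E_0$ and $\mathcal Q_0$ be the Euclidean expressions of Section 5.1 with $W=b\,\partial_r$, evaluated on $u$.

We have $a_t=b_r$, $a_r=b_t$ and $b_{tt}=b_{rr}$. The function
$$f''(s)=\gamma(1+s^2)^{\gamma/2-1}\,\frac{1+(\gamma-1)s^2}{1+s^2}$$
is even and decreases in $|s|$. Thus $b$ is concave in $r$ for $t\ge0$, and $b/r\ge b_r$. By (5.4), $\mathcal Q_0\ge0$.

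Write $\tilde\partial u=u_r+\frac{n-1}{2r}u$. Integration by parts gives
$$
\int a u_r^2=\int a(\tilde\partial u)^2+c_na\frac{u^2}{r^2}+\frac{n-1}{2r}a_ru^2.\tag{6.3}
$$
Since $\ell_t=\frac{n-1}{2r}a_r$, it follows that
$$
\mathcal E_0=\int\tfrac14f(t+r)(u_t+\tilde\partial u)^2+\tfrac14f(t-r)(u_t-\tilde\partial u)^2+\tfrac a2\Big(|\nabla^\perp u|^2+c_n\frac{u^2}{r^2}\Big)\approx E.
$$

*Step 2: the identity on $(\Omega,g)$.* Apply (5.3) with the same $a$ and $\ell$, and with $W=\psi b\,\partial_r$, which vanishes near $\partial\Omega$. We have
$$|\partial a|+|\ell|+|\partial W|+\langle x\rangle^{-1}|W|\lesssim\tau_+^\nu.$$
The function $\ell=\frac{n-1}4\int_{-1}^1f'(t+sr)\,ds$ is smooth, with bounded first and second derivatives. Hence (1.3) gives $|\mathcal Q-\mathcal Q_0|\lesssim\mathrm{Err}$, where
$$
\mathrm{Err}(t)=\int\tau_+^\nu\langle x\rangle^{-2-\delta}(|\partial u|^2+u^2)\,dx.
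$$
Next,
$$
\int F(u)Mu=\frac d{dt}\int a\Phi(u)+\int\ell uF(u)-(a_t+\operatorname{div}W)\Phi(u).
$$
The last integral is $O(\int\tau_+^\nu|u|^q)$, so its time integral is $O(N^q)$ by (2.3). In the same way, using the bound on $\nabla V$,
$$\int VuMu=\frac d{dt}\int\tfrac12aVu^2+O(\mathrm{Err}).$$
Put $\tilde{\mathcal E}=\mathcal E+\frac12\int aVu^2$. We obtain
$$
\Big[\tilde{\mathcal E}-\int a\Phi(u)\Big]_0^t\le CN^q+C\int_0^t\mathrm{Err}.\tag{6.4}
$$

*Step 3: coercivity.* We claim that
$$
|\tilde{\mathcal E}|\lesssim E,\qquad E\le C\tilde{\mathcal E}+C\|\partial u\|_2^2.\tag{6.5}
$$
Let
$$\mathsf d(u,u_t)=\tfrac12(u_t^2+|\nabla u|_g^2+Vu^2)\sqrt{\det g}-\tfrac12|\partial u|^2.$$
By (6.1),
$$
\tilde{\mathcal E}=\mathcal E_0+\int a\,\mathsf d\,dx+O\Big(\int\tau_+^{-\delta}\mathsf e\,dx\Big),\qquad|a\,\mathsf d|\lesssim\langle x\rangle^{-\delta}\mathsf e.
$$
This gives the first bound in (6.5). For bounded $t$ it also gives the second, by splitting the integrals at a large radius and using Hardy's inequality.

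For large $t$, let $\xi(r)$ equal $1$ for $r\le t^{1/4}$, vanish for $r\ge t^{1/2}$, and be linear in $\log r$ in between. Then $|\xi'|\le4/(r\log t)$. Since $|a-f(t)|\lesssim r\tau_+^\nu$, (6.1) gives
$$
\int a\,\mathsf d(u,u_t)\,dx=f(t)\int\mathsf d(\xi u,\xi u_t)\,dx+O(t^{-\delta/4}E).
$$
By the positivity in (1.3), there is $c_0\in(0,1)$ such that
$$
\int\mathsf d(\xi u,\xi u_t)\,dx\ge-\frac{1-c_0}2\int\xi^2u_t^2+|\nabla(\xi u)|^2\,dx.
$$
On the support of $\xi$ we have $f(t\pm r)=(1+o(1))f(t)$. Apply (6.3) to $\xi u$ with $a$ replaced by $1$, and use the bound on $\xi'$. This gives
$$\tfrac12f(t)\int\xi^2u_t^2+|\nabla(\xi u)|^2\,dx\le(1+o(1))\mathcal E_0.$$
So $\tilde{\mathcal E}\ge(c_0-o(1))\mathcal E_0$ as $t\to\infty$, uniformly in $u$. This proves (6.5).

*Step 4: potential energy far outside the cone.* Let $C_0$ be large and $R\ge C_0$. Let $\tilde u$ solve (1.1) with data $(\psi_{R/4}-\psi_{4R})(u_0,u_1)$. For $t\le R/C_0$, finite propagation speed shows that $\tilde u=u$ on $R\le r\le2R$ and that $\tilde u$ is supported in $r\le9R$.

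Put $z(t)=R^{\nu+1/2}\|\partial\tilde u(t)\|_2$. By (2.4) and (2.1), $\|\tilde u(t)\|_q^q\lesssim R^{-2\nu-1}z^q$. Conservation of energy gives $z^2\lesssim\varepsilon^2+z^q$, so $z\lesssim\varepsilon$ by continuity. Multiply by $R^\gamma$ and sum over dyadic $R\ge C_0(1+t)$. In the remaining region $\tau_+\lesssim1+t$. Therefore
$$
\int a|\Phi(u)|\lesssim\varepsilon^q+\Theta(t),\qquad\Theta(t)=(1+t)\int\tau_+^\nu|u|^q\,dx.
$$
At $t=0$ the left side is $O(\varepsilon^q)$. By (2.3), $\int\Theta(t)(1+t)^{-1}dt\lesssim N^q$. Combining this with (5.2), (6.4) and (6.5) gives
$$
E(t)\lesssim N_1^2+\Theta(t)+\int_0^t\mathrm{Err}.\tag{6.6}
$$

*Step 5: the error term.* Since $q<4$, we have $2\beta>\nu$. Fix $\eta\in(0,\frac14)$ with $\nu+3\eta\le2\beta$.

By (6.1), the part of $\mathrm{Err}(t)$ from $r\ge t^\eta$ is $O((1+t)^{-1-\eta\delta}E(t))$.

Now consider the part from $r\le t^\eta$, and let $T_0$ be large. Its integral over $t\le T_0$ is at most $C(T_0)N_1^2$, by (5.2). For $T\ge T_0$, Lemma 5 and (6.2) bound its integral over $[T,2T]$ by
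$$
CT^{\nu+2\eta}\|v_T\|_{LE}^2\lesssim T^{2\eta-1}\mathcal M+T^{-\eta}N^q.
$$
Sum over dyadic $T\ge T_0$ and apply Gronwall's inequality to (6.6). This gives
$$
E(t)\le C(T_0)N_1^2+CT_0^{-1/2}\mathcal M+C\Theta(t),
$$
with $C$ independent of $T_0$. Average in time and choose $T_0$ large. We obtain $\mathcal M\lesssim N_1^2$.

*Step 6: conclusion.* Since $\gamma/2>\nu>\beta$, Lemma 5 and (6.2) give
$$\|\partial v_T\|_{L^\infty L^2}+\|v_T\|_{LE}\lesssim N_1T^{-\beta}.$$
For $T\ge32R$ and $2\le m\le\infty$, interpolation between $m=2$ and $m=\infty$ yields
$$
\|e_R\|_{L^m([T,2T])}\lesssim R^{2\sigma/m}T^{-\beta}N_1\le R^{\beta+1/m}T^{-\beta}N_1.
$$
For times $t\lesssim R$ we use $e_R\lesssim N_1$, which follows from (5.2). Hence $Z\lesssim N_1$. ∎

## 7. Proof of the theorem

**A priori bound.** Under the extra assumptions of Section 4, Propositions 3 and 6 and (5.2) give
$$N\le C(\varepsilon+N^{q/2})$$
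whenever $N$ is small. The quantity $N$ is continuous in $T_*$ and is $O(\varepsilon)$ at $T_*=0$. Since $q>2$, for small $\varepsilon$ we get $N+Z\lesssim\varepsilon$ for all $T_*$.

**Existence.** For general $F$ and data, let $u^j$ solve (1.1) with nonlinearity $F_j(u)=F(\max(-j,\min(u,j)))$ and data $(1-\psi_j)(u_0,u_1)$. The hypotheses hold uniformly in $j$. So $u^j$ is $O(\varepsilon)$ in $X\cap L^\infty L^q$, and $\partial u^j$ is $O(\varepsilon)$ in $L^\infty L^2$.

Since $q<2n/(n-2)$, the theorems of Rellich and Arzelà–Ascoli give a subsequence converging in $C([0,T];L^q_{loc})$ for every $T$. Call the limit $u$. Then $F_j(u^j)\to F(u)$ in $L^{q'}_{loc}$. The equation bounds $\partial_t^2u^j$ in $L^\infty H^{-1}$, so $\partial u^j(t)\rightharpoonup\partial u(t)$ for every $t$. Thus $u$ is a global finite-energy solution with the given data and the stated bounds.

**Scattering and continuity in cases (a)–(d).** Apply Lemma 4 and (5.10) to $u^j$, with $\zeta=1$ and $I=[T-1,2T-1]$, for $T=1,2,4,\dots$ By (2.3), $L\lesssim\varepsilon T^{-\alpha}$. The bound on $Z$ gives $\|K\|_{L^2L^2}\lesssim\varepsilon T^{-\beta}$.

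Put $\omega=(p-1)\alpha-\kappa$, which lies in $(0,\beta)$, and $h_T=T^{\kappa/2}\|H\|_*$. Then
$$
h_T\lesssim T^\kappa L^{p-1}(\varepsilon+h_T)\lesssim\varepsilon^{p-1}T^{-\omega}(\varepsilon+h_T),
$$
so $h_T\lesssim\varepsilon^pT^{-\omega}$. The resulting bounds (5.6) pass to the weak limit $u$.

The function $\mathcal U(t)=e^{-itB}(u_t+iBu)$ satisfies $\mathcal U'=e^{-itB}F(u)$. Summing (5.6) over $\lambda$ and $T$ gives
$$\|\mathcal U(t')-\mathcal U(t)\|_2\lesssim\varepsilon(1+t)^{-\omega}\qquad\text{for }t'\ge t.$$
So $\mathcal U$ has a limit in $L^2$ as $t\to\infty$. This limit defines $u_+$ and gives the stated rate. The sum over $\lambda$ converges uniformly and each term is continuous in time, so $\mathcal U$ is continuous in $L^2$.

**Uniqueness in cases (a)–(d).** Let $u$ and $\tilde u$ be finite-energy solutions with the same data. By (2.4) both lie in $L^\infty_{loc}L^q$. Their difference $z$ lies in $L^\infty_{loc}H_0^1$ and is given by Duhamel's formula with source $F(u)-F(\tilde u)\in L^\infty_{loc}H^{-1}$.

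In cases (a)–(c), sum (5.8) over $\lambda$, using $\partial_t\Pi_1z$ for the lowest frequencies. On an initial interval of length at most $1$ this gives
$$
\|z\|_{L^q}\lesssim\|F(u)-F(\tilde u)\|_{L^{q'}}\lesssim(\|u\|_{L^q}+\|\tilde u\|_{L^q})^{p-1}\|z\|_{L^q}.
$$
Thus $z=0$ on a short interval, and we iterate.

In case (d), Sobolev's inequality gives
$$\|F(u)-F(\tilde u)\|_{\dot H^{-1}}\lesssim(\|\nabla u\|_2+\|\nabla\tilde u\|_2)^{2/(n-2)}\|z\|_2.$$
The energy estimate in $L^2\times\dot H^{-1}$ and Gronwall's inequality give $z=0$. ∎
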